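\documentclass{amsart}

\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{mathtools}

\numberwithin{equation}{section}

\newtheorem{lemm}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thrm}[equation]{Theorem}
\newtheorem{coro}[equation]{Corollary}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\Kp}{K^{\perf}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Qp}{\mathbb{Q}_{p}}
\newcommand{\Zp}{\mathbb{Z}_{p}}
\newcommand{\one}{\mathbf{1}}

\title{Semisimple $F$-isocrystals without connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To an overconvergent $F$-isocrystal on a smooth variety we attach a vector space with a Frobenius, defined over the overconvergent Witt vectors of the perfect closure of the function field. We show that this functor is fully faithful on semisimple objects, and that the Tannakian group of this Frobenius module is opposite to the parabolic group of Crew and D'Addezio. We also prove that pullback to the perfection is fully faithful on semisimple convergent $F$-isocrystals. This gives isogeny theorems over perfect bases and over algebraically closed fields.
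\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a smooth connected variety over a perfect field $k$ of characteristic $p$. The overconvergent de Rham-Witt complex of Davis, Langer and Zink \cite{dlz} gives an approach to the rigid cohomology of $X$ in which the Frobenius is globally defined. One would like to describe the coefficients of that cohomology in the same terms, as Bloch did for crystals \cite{bloch}. This was proposed by Ertl \cite{ertl}. Muñoz-{}-Bertrand constructed pseudovaluations on the complex for this purpose \cite{pseudo}, and later described overconvergent $F$-isocrystals by modules over overconvergent Witt vectors, carrying a Frobenius and an integrable de Rham-Witt connection \cite{connections}.

In all of these descriptions the connection is part of the data, and there is a good reason for it. Let $K$ be the function field of $X$ and $\Kp$ its perfect closure. The fibre of an $F$-isocrystal $E$ at $\Kp$ is just a vector space over $W(\Kp)[1/p]$ with a Frobenius $\varphi$. It is the direct sum of its isoclinic parts, even if $E$ is irreducible. For this reason the full faithfulness theorems of de Jong \cite{dejong} and Kedlaya \cite{kedfull} fail over perfect fields, and so does Tate's isogeny theorem for $p$-divisible groups.

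In this paper, we show that a growth condition on Witt vectors restores what was lost. The fibre of an overconvergent $F$-isocrystal $E$ descends canonically to a Frobenius module $D_{\Kp}(E)$ over the field $W^{\dagger}(\Kp)[1/p]$ of overconvergent Witt vectors. We call $E$ \textbf{semisimple} if its underlying isocrystal is. This covers the semisimple objects of the category of $F$-isocrystals \cite[\S3.2]{parabolicity}, and all pure objects when $k$ is finite \cite[\S4.3]{abecaro}. Our main result, theorem \ref{main}, states that for semisimple $E_{1}$ and $E_{2}$:
\begin{equation*}
\Hom(E_{1},E_{2})=\Hom_{\varphi}\left(D_{\Kp}(E_{1}),D_{\Kp}(E_{2})\right)\text{.}
\end{equation*}
Thus a single matrix of Witt vectors determines $E$, and a linear map commuting with Frobenius between the associated de Rham-Witt connections is automatically horizontal. It is even enough that the Witt coordinates of the map grow subexponentially. We also prove that pullback to the perfection $X^{\perf}$ is fully faithful on semisimple convergent $F$-isocrystals (theorem \ref{convergent}). In particular, for abelian schemes over a smooth proper variety $X$ over a finite field:
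\begin{equation*}
\Hom_{X}(\mathcal{A}_{1},\mathcal{A}_{2})\otimes\Zp=\Hom_{X^{\perf}}(\mathcal{A}_{1}[p^{\infty}],\mathcal{A}_{2}[p^{\infty}])\text{.}
\end{equation*}

For an arbitrary $E$, with monodromy group $G$, we determine how much of $G$ is seen by Frobenius. Answering a question of Crew \cite{crew}, D'Addezio proved that forgetting overconvergence replaces $G$, when the slopes are constant, by the stabilizer of the slope filtration \cite{parabolicity}. We prove that passing to $D_{\Kp}(E)$ replaces $G$ by the stabilizer $P$ of the \emph{opposite} filtration. Over an algebraic closure $\Kb$, one keeps the slope torus and the whole subgroup of $P$ acting trivially on the graded pieces (theorem \ref{monodromy}). So the Dieudonné-Manin classification is far from holding for $D_{\Kb}(E)$, which behaves more like a Hodge structure and satisfies a Torelli theorem. For instance, it determines a non-isotrivial elliptic curve over $\Kb$ up to isogeny, with neither a connection nor a Galois action. We do not describe the essential image of these functors.

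Our method owes much to earlier work. The reverse filtration, and the use of a linear disjointness statement, go back to de Jong's study of $k((t))$ \cite[\S5 and \S8]{dejong}. Proposition \ref{hull} is a mirror image of the theorem of Tsuzuki \cite{tsuzuki} and D'Addezio \cite{parabolicity} on overconvergent hulls of convergent subobjects, and we follow D'Addezio in passing to groups through Chevalley's theorem. The closest results over perfect fields are these theorems and their diophantine counterparts \cite{ambrosidaddezio,ambrosi}. They concern an extreme slope, for which no growth condition is needed. Endomorphisms sit in the middle slope of $E^{\vee}\otimes E$, where it is. Our proofs do not rely on these results, and they work in any dimension without restricting to curves.

The first section introduces overconvergent Witt vectors of perfect fields and the functors $D$. The second one is the core of the paper, and classifies the isoclinic submodules of $D_{\Kp}(E)$. Full faithfulness is deduced in the third section, and the monodromy groups are computed in the last one.

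\section{Overconvergent Witt vectors of a perfect field}

We keep the notations $k$, $X$ and $K\subset\Kp\subset\Kb$. The letter $L$ stands for either $\Kp$ or $\Kb$. We put $B(L)\coloneqq W(L)[1/p]$, and write $\varphi$ for its Frobenius. All $F$-isocrystals are taken with respect to the absolute Frobenius, and $\one$ is the trivial one.

Let $T\subset K$ be a finite set. The \textbf{degree} $\deg_{T}(y)\in[0,+\infty]$ of a nonzero $y\in\Kb$ is the infimum of the $c\geqslant0$ such that
\begin{equation*}
\lvert y\rvert\leqslant\max\left(\{1\}\cup\{\lvert t\rvert\mid t\in T\}\right)^{c}
\end{equation*}
for every nonarchimedean absolute value on $\Kb$ which is trivial on $k$. We put $\deg_{T}(0)\coloneqq-\infty$. Clearly:
\begin{gather*}
\deg_{T}(y+z)\leqslant\max\{\deg_{T}(y),\deg_{T}(z)\}\text{,}\\
\deg_{T}(yz)\leqslant\deg_{T}(y)+\deg_{T}(z)\text{,}\qquad\deg_{T}(y^{p})=p\deg_{T}(y)\text{.}
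\end{gather*}
The degree is invariant under automorphisms of $\Kb$ over $k(T)$, and it is not $+\infty$ on elements integral over $k[T]$. If $T$ is integral over $k[T']$, then $\deg_{T'}\leqslant C\deg_{T}$ for some constant $C>0$.

For $x=\sum_{i\geqslant0}p^{i}[x_{i}]\in W(\Kb)$, $n\in\mathbb{N}$ and $\varepsilon>0$, we set:
\begin{equation*}
\delta_{n}(x)\coloneqq\max_{i\leqslant n}\deg_{T}(x_{i})\text{,}\qquad\gamma_{\varepsilon}(x)\coloneqq\inf_{i}\{i-\varepsilon\deg_{T}(x_{i})\}\text{.}
\end{equation*}
The second formula also makes sense on $B(\Kb)$. For a matrix, $\gamma_{\varepsilon}$ is the minimum over the entries. Note that $\gamma_{\varepsilon}(\varphi^{-1}(x))\geqslant\gamma_{\varepsilon}(x)$, and that the sets $\{\gamma_{\varepsilon}\geqslant c\}$ are $p$-adically closed. The next lemma says in particular that $\gamma_{\varepsilon}$ is a pseudovaluation, like its namesakes in \cite{dlzwitt,pseudo}.

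\begin{lemm}\label{pseudoval}
Whenever the right hand sides are defined, we have:
\begin{align*}
\delta_{n}(x\pm y)&\leqslant\max\{\delta_{n}(x),\delta_{n}(y)\}\text{,}&\delta_{n}(xy)&\leqslant\delta_{n}(x)+\delta_{n}(y)\text{,}\\
\gamma_{\varepsilon}(x\pm y)&\geqslant\min\{\gamma_{\varepsilon}(x),\gamma_{\varepsilon}(y)\}\text{,}&\gamma_{\varepsilon}(xy)&\geqslant\gamma_{\varepsilon}(x)+\gamma_{\varepsilon}(y)\text{.}
\end{align*}
\end{lemm}

\begin{proof}
One has $[u]\pm[v]=\sum_{j}p^{j}[S_{j}^{\pm}(u,v)]$, where $S_{j}^{\pm}$ is a polynomial in $u^{1/p^{j}}$ and $v^{1/p^{j}}$ which is homogeneous of degree $1$ in $u$ and $v$. Hence, for any nondecreasing sequence $(c_{i})$, the conditions $\deg_{T}(x_{i})\leqslant c_{i}$ define a closed subgroup. This gives the inequalities for sums. Those for products follow by writing $xy=\sum_{i,j}p^{i+j}[x_{i}y_{j}]$.
\end{proof}

Let $W_{T}^{\dagger}(L)$ be the ring of all $x\in W(L)$ such that $\gamma_{\varepsilon}(x)\neq-\infty$ for some $\varepsilon>0$. Equivalently, $\delta_{n}(x)\leqslant C(n+1)$ for some $C$ and all $n$. It follows that:
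\begin{equation}\label{small}
\forall x\in W_{T}^{\dagger}(L)\cap p^{m}W(L),\ \liminf_{\varepsilon\to0}\gamma_{\varepsilon}(x)\geqslant m\text{.}
\end{equation}

We put $W^{\dagger}(L)\coloneqq\bigcup_{T}W_{T}^{\dagger}(L)$ and $B^{\dagger}(L)\coloneqq W^{\dagger}(L)[1/p]$, and call their elements \textbf{overconvergent}. These rings are stable under $\varphi$, $\varphi^{-1}$ and $\Gal(\Kb/\Kp)$, and $B^{\dagger}(\Kb)$ does not change if $K$ is replaced by a finite extension. The overconvergent Witt vectors of $k[T]$ in the sense of \cite{dlzwitt} lie in $W^{\dagger}_{T}(\Kp)$.

More generally, $x\in W(L)$ is \textbf{subexponential} if there is a $T$ such that for every $c>1$ the sequence $c^{-n}\delta_{n}(x)$ is bounded above. We extend this notion to $B(L)$ by inverting $p$. By lemma \ref{pseudoval}, subexponential elements form a $B^{\dagger}(L)$-algebra.

\begin{prop}
The ring $W^{\dagger}(L)$ is a discrete valuation ring with uniformizer $p$ and completion $W(L)$.
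\end{prop}

\begin{proof}
It contains all Teichmüller representatives, and $W^{\dagger}(L)\cap pW(L)=pW^{\dagger}(L)$. So we only need to invert $1-y$ for $y\in pW^{\dagger}(L)$. By \eqref{small} we may assume $\gamma_{\varepsilon}(y)\geqslant0$, and then $\gamma_{\varepsilon}(\sum_{n}y^{n})\geqslant0$.
\end{proof}

A \textbf{chart} is a nonempty affine open $U=\Spec A$ of $X$ with a finite étale map $k[t]\coloneqq k[t_{1},\ldots,t_{d}]\to A$. Charts form a basis of the topology of $X$ by \cite[Theorem 1]{kedcovers}. Given a chart, let $A^{\dagger}$ be the finite étale lift of $A$ over the weak completion $W(k)[t]^{\dagger}$. Let $\widehat{A}$ be its $p$-adic completion, and let $\Gamma$ be the completion of $\widehat{A}_{(p)}$, a Cohen ring for $K$. These rings have a Frobenius lift with $t_{i}\mapsto t_{i}^{p}$. There is a unique $W(k)$-embedding $\Gamma\subset W(\Kp)$ which lifts $K\subset\Kp$ and sends $t_{i}$ to $[t_{i}]$, and it commutes with Frobenius. By \cite[Proposition 3.2]{dlz} it sends $A^{\dagger}$ to overconvergent Witt vectors of $A$, so:
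\begin{equation*}
A^{\dagger}\subset W_{t}^{\dagger}(\Kp)\text{.}
\end{equation*}

The monomials $t^{\alpha}$, for $\alpha\in(\mathbb{Z}[1/p]\cap[0,1))^{d}$, form a basis of $\Kp$ over $K$ and of $A^{\perf}$ over $A$. So any $x\in W(\Kp)$ is uniquely a $p$-adically convergent series
\begin{equation*}
x=\sum_{\alpha}\pi_{\alpha}(x)[t^{\alpha}]\text{,}\qquad\pi_{\alpha}(x)\in\Gamma\text{,}
\end{equation*}
and the maps $\pi_{\alpha}$ are $\Gamma$-linear. This is a perfect version, in degree zero, of the decomposition into integral and fractional parts used in \cite{dlz,pseudo}.

\begin{lemm}\label{projections}
We have $\pi_{\alpha}(W(A^{\perf}))\subset\widehat{A}$ and $\pi_{\alpha}(W_{t}^{\dagger}(\Kp))\subset A^{\dagger}$.
\end{lemm}

\begin{proof}
The first inclusion is clear. For the second, assume first that $A=k[t]$. An element $y\in\Kp$ of finite degree lies in $k[t^{1/p^{\infty}}]$ and has total degree at most $\deg_{t}(y)$, as one sees with the absolute values attached to the prime divisors of $\mathbb{P}^{d}$. Suppose $\gamma_{\varepsilon}(x)\geqslant-C$. Define $x^{(0)}\coloneqq x$ and $x^{(i)}=P_{i}+px^{(i+1)}$, where $P_{i}$ is the sum of the Teichmüller representatives of the monomials of $x^{(i)}\bmod p$. By induction and lemma \ref{pseudoval}, we have $\gamma_{\varepsilon}(p^{i}x^{(i)})\geqslant-C$, and these monomials have total degree at most $(i+C)/\varepsilon$. Hence $\pi_{\alpha}(x)=\sum_{i}p^{i}\pi_{\alpha}(P_{i})$ lies in $W(k)[t]^{\dagger}$.

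In general, since $A^{\dagger}$ is finite étale, there are finitely many $e_{j},e_{j}^{*}\in A^{\dagger}$ such that $x=\sum_{j}\Tr(xe_{j}^{*})e_{j}$ for all $x\in A^{\dagger}$. This identity extends to
\begin{equation*}
W(\Kp)=A^{\dagger}\otimes_{W(k)[t]^{\dagger}}W(k(t)^{\perf})\text{,}
\end{equation*}
where the trace is the sum over the $k(t)^{\perf}$-embeddings of $\Kp$ in $\Kb$. These embeddings preserve $\deg_{t}$. So if $x\in W_{t}^{\dagger}(\Kp)$, the first case applies to each $\Tr(xe_{j}^{*})$, and $\pi_{\alpha}(x)=\sum_{j}\pi_{\alpha}(\Tr(xe_{j}^{*}))e_{j}$ lies in $A^{\dagger}$.
\end{proof}

Let $E$ be an overconvergent $F$-isocrystal on $X$. On a chart, it is given by a finite projective $A^{\dagger}[1/p]$-module $M_{U}$ with an overconvergent integrable connection and a horizontal Frobenius \cite[\S2.5]{berthelot}. Its fibre at $\Spec L$ is $E_{L}=M_{U}\otimes B(L)$. We define:
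\begin{equation*}
D_{L}(E)\coloneqq M_{U}\otimes B^{\dagger}(L)\subset E_{L}\text{.}
\end{equation*}

\begin{prop}\label{independence}
Let $X'\to X$ be a dominant étale map, with $X'$ connected of function field $K'\subset\Kb$. Let $(U',t')$ be a chart of $X'$ mapping to $U$, and let $M_{U'}$ be the module attached to the pullback of $E$. Then, inside $E_{\Kb}$:
\begin{equation*}
M_{U'}\subset M_{U}\otimes W_{t'}^{\dagger}(K'^{\perf})[1/p]\text{.}
\end{equation*}
In particular $D_{L}$ is an exact tensor functor which does not depend on the chart, and $D_{\Kb}$ commutes with such pullbacks.
\end{prop}

\begin{proof}
Choose a lift $g\colon A^{\dagger}\to A'^{\dagger}$ of $U'\to U$, so that $M_{U'}=g^{*}M_{U}$. Both $A^{\dagger}$ and $A'^{\dagger}$ lie in $W_{t'}^{\dagger}(K'^{\perf})$, and $h_{i}\coloneqq g(t_{i})-[t_{i}]$ is divisible by $p$. For $m\in M_{U}$, the image of $g^{*}m$ in the fibre is the Taylor series $\sum_{n\in\mathbb{N}^{d}}\frac{\partial^{n}m}{n!}\otimes h^{n}$.

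Write $A^{\dagger}$ as a quotient of some $W(k)[y_{1},\ldots,y_{s}]^{\dagger}$, and fix generators $m_{j}$ of $M_{U}$. As the connection is overconvergent, there are $\rho>1$, $C>0$ and power series $f_{n,j}$ in $y$ such that $\frac{\partial^{n}m}{n!}=\sum_{j}f_{n,j}m_{j}$, and such that the Gauss norm of radius $\rho$ of $f_{n,j}$ is at most $p^{C+\lvert n\rvert/4}$. By \eqref{small}, for small $\varepsilon$ we have $\gamma_{\varepsilon}(y_{i})\geqslant-\log_{p}\rho$ and $\gamma_{\varepsilon}(h_{i})\geqslant1/2$. Then $\gamma_{\varepsilon}(f_{n,j}h^{n})\geqslant\lvert n\rvert/4-C$, so the sums $\sum_{n}f_{n,j}h^{n}$ are overconvergent. The last assertions follow by comparing dimensions.
\end{proof}

\section{Isoclinic submodules}

A \textbf{$\varphi$-module} over a $\varphi$-stable subfield of $B(\Kb)$ is a finite dimensional vector space with a semilinear map $\varphi$ whose image spans it. A \textbf{submodule} is a $\varphi$-stable subspace, and slopes are computed over $B(\Kb)$. The \textbf{generic slopes} of an $F$-isocrystal are those of its fibre at $\Kp$.

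For a $\varphi$-module $D$ over $B^{\dagger}(L)$ we put $\widehat{D}\coloneqq D\otimes B(L)$. As $L$ is perfect, we have the slope decomposition $\widehat{D}=\bigoplus_{\lambda}\widehat{D}_{\lambda}$. The first two statements below are global variants of well-known local ones (see \cite[\S5]{dejong} and \cite{kedliu}).

\begin{prop}\label{reverse}
For every $\lambda$, the subspace $\bigoplus_{\mu\geqslant\lambda}\widehat{D}_{\mu}$ is spanned by a submodule $D^{\geqslant\lambda}$ of $D$.
\end{prop}

\begin{proof}
By induction it is enough to treat the largest slope $\lambda$. Let $b$ be a common denominator of the slopes, and put $\psi\coloneqq p^{b\lambda}\varphi^{-b}$. There are lattices $\Lambda_{\mu}\subset\widehat{D}_{\mu}$ such that $\psi(\Lambda_{\mu})=p^{b(\lambda-\mu)}\Lambda_{\mu}$. Take a basis of $\bigoplus_{\mu}\Lambda_{\mu}$ adapted to this sum and starting with $\Lambda_{\lambda}$, and replace it by a basis of $D$ congruent to it modulo $p$. The matrix of $\psi$ then has four blocks $\Psi_{ij}$ with entries in $W^{\dagger}(L)$. The block $\Psi_{11}$ is invertible, and the other three are divisible by $p$.

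In this basis $\Lambda_{\lambda}$ is the graph of a matrix $Y$ with entries in $pW(L)$. Since $\Lambda_{\lambda}$ is stable under $\psi$, this matrix is a fixed point of:
\begin{equation*}
\Theta(Y)\coloneqq\left(\Psi_{21}+\Psi_{22}\varphi^{-b}(Y)\right)\left(\Psi_{11}+\Psi_{12}\varphi^{-b}(Y)\right)^{-1}\text{.}
\end{equation*}
The map $\Theta$ is a $p$-adic contraction, so $Y=\lim_{n}\Theta^{n}(0)$. By \eqref{small}, choose $T$ and $\varepsilon$ such that $\gamma_{\varepsilon}(\Psi_{11}^{-1})\geqslant-1/4$ and $\gamma_{\varepsilon}\geqslant3/4$ on the other three blocks. Expanding the inverse as a geometric series, we see that $\Theta$ preserves the condition $\gamma_{\varepsilon}\geqslant0$. Hence $\gamma_{\varepsilon}(Y)\geqslant0$.
\end{proof}

When $\lambda$ is the largest slope of $D\neq0$, we write $D^{\mathrm{top}}\coloneqq D^{\geqslant\lambda}$.

\begin{lemm}\label{isoclinic}
Suppose $D$ is isoclinic of slope $a/b$. Then every $v\in\widehat{D}$ with $\varphi^{b}(v)=p^{a}v$ lies in $D$. In particular, if $L=\Kb$ then $D$ has a basis of such vectors.
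\end{lemm}

\begin{proof}
We may assume $L=\Kb$. By the Dieudonné-Manin theorem, $\widehat{D}$ has a basis fixed by $\psi\coloneqq p^{a}\varphi^{-b}$. In a basis of $D$ congruent to it modulo $p$, the matrix $\Psi$ of $\psi$ is overconvergent and congruent to $1$. So we may assume $\gamma_{\varepsilon}(\Psi)\geqslant0$. After scaling, $v$ is a column vector $\sum_{i\geqslant0}p^{i}[v_{i}]$ with $v=\Psi\varphi^{-b}(v)$.

Suppose that $u\coloneqq\sum_{j<i}p^{j}[v_{j}]$ satisfies $\gamma_{\varepsilon}(u)\geqslant0$. Then the same holds for:
\begin{equation*}
\Psi\varphi^{-b}(u)-u\equiv p^{i}\left[v_{i}-v_{i}^{1/p^{b}}\right]\pmod{p^{i+1}}\text{.}
\end{equation*}
Since $\lvert y\rvert=\lvert y-y^{1/p^{b}}\rvert$ whenever $\lvert y\rvert>1$, the entries of $v_{i}$ have degree at most $i/\varepsilon$. By induction, $\gamma_{\varepsilon}(v)\geqslant0$.
\end{proof}

A vector of $\widehat{D}$ is \textbf{subexponential} if its coordinates in a basis of $D$ are. This does not depend on the basis.

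\begin{prop}\label{growth}
Every subexponential $v\in\widehat{D}$ with $\varphi(v)=v$ lies in $D$.
\end{prop}

\begin{proof}
We may assume $L=\Kb$ and $D=D^{\geqslant0}$. If all slopes are zero, we apply lemma \ref{isoclinic}. Otherwise $D^{\mathrm{top}}$ has slope $a/b$ with $a,b\geqslant1$. By induction on the dimension, applied to $D/D^{\mathrm{top}}$, we can write $v=u+w$ with $u\in D$ and $w$ a subexponential vector of $\widehat{D}_{a/b}$. Then $w-\varphi^{b}(w)=\varphi^{b}(u)-u$ lies in $D^{\mathrm{top}}$. So in the basis given by lemma \ref{isoclinic}, each coordinate $y$ of $w$ satisfies:
\begin{equation*}
y=p^{a}\varphi^{b}(y)+z\text{,}\qquad z\in B^{\dagger}(\Kb)\text{.}
\end{equation*}

After scaling, $y\in W(\Kb)$. Choose $T$ for which $y$ is subexponential and $\delta_{n}(z)\leqslant Cn$ for all $n\geqslant1$, with $C>0$. Suppose that $\delta_{n}(y)>C(n+a)$ for some $n$. Then $\delta_{n+a}(p^{a}\varphi^{b}(y))=p^{b}\delta_{n}(y)>\delta_{n+a}(z)$, and lemma \ref{pseudoval} gives:
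\begin{equation*}
\delta_{n+a}(y)=p^{b}\delta_{n}(y)>C(n+2a)\text{.}
\end{equation*}
Iterating, $\delta_{n+ma}(y)=p^{mb}\delta_{n}(y)$ for all $m$, which is impossible as $y$ is subexponential. So $\delta_{n}(y)\leqslant C(n+a)$ for all $n$, and $y$ is overconvergent.
\end{proof}

We now fix a chart, and treat two cases at once. In the \textbf{overconvergent case} we put $R\coloneqq A^{\dagger}[1/p]$ and $\widetilde{R}\coloneqq W_{t}^{\dagger}(\Kp)[1/p]$. In the \textbf{convergent case} we put $R\coloneqq\widehat{A}[1/p]$ and $\widetilde{R}\coloneqq W(A^{\perf})[1/p]$. Let $Q$ and $\widetilde{Q}$ be the fraction fields of $R$ and $\widetilde{R}$, and put $\mathcal{E}\coloneqq\Gamma[1/p]$ and $B\coloneqq B(\Kp)$. Thus $\mathcal{E}$ and $\widetilde{Q}$ are two $\varphi$-stable extensions of $Q$ inside $B$.

\begin{lemm}\label{disjoint}
The multiplication map $\mathcal{E}\otimes_{Q}\widetilde{Q}\to B$ is injective.
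\end{lemm}

\begin{proof}
Let $g_{j}\in\mathcal{E}$ be linearly independent over $Q$, and suppose $\sum_{j}g_{j}x_{j}=0$ with $x_{j}\in\widetilde{Q}$. Clearing denominators, we may assume $x_{j}\in\widetilde{R}$. Then $\sum_{j}g_{j}\pi_{\alpha}(x_{j})=0$ for all $\alpha$, and $\pi_{\alpha}(x_{j})\in R$ by lemma \ref{projections}. So all $\pi_{\alpha}(x_{j})$ vanish, and $x_{j}=0$.
\end{proof}

Recall that a nonzero $\varphi$-module over the complete field $\mathcal{E}$ has an isoclinic submodule which accounts for its smallest slope with its full multiplicity. Moreover, an isoclinic module of slope $a/b$ has a basis in which the matrix of $p^{-a}\varphi^{b}$ is invertible over $\Gamma$ \cite[\S14.4]{kedbook}.

\begin{lemm}\label{descent}
Let $Z$ be an isoclinic $\varphi$-module over $\mathcal{E}$. Then every submodule of $Z\otimes B$ is defined over $\mathcal{E}$.
\end{lemm}

\begin{proof}
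In a basis as above, a submodule gives a point $z$ of a Grassmannian with values in $W(\Kp)$. For every $m$ we have $z=g_{m}\varphi^{bm}(z)$, with $g_{m}$ an invertible matrix over $\Gamma$. Any element of $W(\Kp)/p^{n}$ is a finite sum $\sum_{\alpha}c_{\alpha}[t^{\alpha}]$ with $c_{\alpha}\in\Gamma$, so large powers of $\varphi$ send it to $\Gamma/p^{n}$. Hence $z$ is defined over $\Gamma$ modulo $p^{n}$ for all $n$, and therefore over $\Gamma$.
\end{proof}

The next proposition is the key step. Its first part only involves Frobenius, and the second one shows that differentiating can only add smaller slopes.

\begin{prop}\label{localhull}
In either case, let $E$ be an $F$-isocrystal on $U$, given by an $R$-module $M$. Let $N\subset M\otimes\widetilde{Q}$ be a nonzero isoclinic submodule of slope $\lambda$. Then there is a subobject $E_{N}\subset E$ such that:
\begin{enumerate}
\item the generic slopes of $E_{N}$ are at most $\lambda$, and the part of slope $\lambda$ of its fibre at $\Kp$ is $N\otimes B$;
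\item for any nonempty open $U'\subset U$, every subobject of $E|_{U'}$ whose fibre contains $N$ contains $E_{N}|_{U'}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $M_{0}\subset M\otimes Q$ be the smallest $Q$-subspace such that $N\subset M_{0}\otimes\widetilde{Q}$. Its annihilator consists of the linear forms vanishing on $N$, and is stable under $\varphi$. So $M_{0}$ is a submodule, and the restriction map $M_{0}^{\vee}\to N^{\vee}$ is injective. By lemma \ref{disjoint}, the $\varphi$-equivariant map
\begin{equation}\label{injection}
\mathcal{E}\otimes_{Q}M_{0}^{\vee}\longrightarrow\mathcal{E}\otimes_{Q}N^{\vee}\longrightarrow B\otimes_{\widetilde{Q}}N^{\vee}
\end{equation}
is injective too.

Let $\mu$ be the largest slope of $M_{0}$, and let $Z\subset\mathcal{E}\otimes M_{0}^{\vee}$ be the submodule of smallest slope $-\mu$. Then \eqref{injection} induces a nonzero map $B\otimes_{\mathcal{E}}Z\to B\otimes N^{\vee}$ between isoclinic modules, so $\mu=\lambda$. The kernel of this map is defined over $\mathcal{E}$ by lemma \ref{descent}, hence it is zero. Thus the multiplicity of $\lambda$ in $M_{0}$ is at most $\dim N$, and $N\otimes B$ is the whole part of slope $\lambda$ of $M_{0}\otimes B$.

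Let $\theta_{i}$ be the action of $t_{i}\partial/\partial t_{i}$ on $M\otimes Q$. We have $\theta_{i}\varphi=p\varphi\theta_{i}$. Put $M_{-1}\coloneqq0$ and $M_{n+1}\coloneqq M_{n}+\sum_{i}\theta_{i}(M_{n})$ for $n\geqslant0$. These are submodules, and the $\theta_{i}$ induce a $Q$-linear surjection
\begin{equation*}
(M_{n}/M_{n-1})^{d}\longrightarrow M_{n+1}/M_{n}
\end{equation*}
which carries $p^{-1}\varphi$ to $\varphi$. So the slopes of $M_{n}/M_{n-1}$ are at most $\lambda-n$. The union $M_{\infty}$ of the $M_{n}$ is stable under $\varphi$ and the connection, has slopes at most $\lambda$, and has the same part of slope $\lambda$ as $M_{0}$.

The $R$-module $M\cap M_{\infty}$ is finite, and stable under $\varphi$ and the connection. Finite $R$-modules with a connection are projective, so it is a direct summand of $M$, and its connection inherits convergence or overconvergence. Its linearized Frobenius is an injective horizontal map between modules of the same rank, hence is bijective. It therefore defines a subobject $E_{N}$ satisfying (1).

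A subobject as in (2) gives a subspace $M'\subset M\otimes\mathcal{E}$, stable under the connection, with $N\subset M'\otimes B$. An $\mathcal{E}$-linear form vanishing on $M'$ vanishes on $N$, hence on $M_{0}$ because \eqref{injection} is injective. So $M'$ contains $M_{0}$, and then $M_{\infty}$. This proves (2), since inclusions of subobjects can be tested on one fibre.
\end{proof}

\begin{prop}\label{hull}
Let $E$ be an overconvergent $F$-isocrystal on $X$, and let $N$ be a nonzero isoclinic submodule of $D_{\Kp}(E)$. Let $E_{N}\subset E$ be the smallest subobject such that $N\subset D_{\Kp}(E_{N})$. Then $N=D_{\Kp}(E_{N})^{\mathrm{top}}$.
\end{prop}

\begin{proof}
Fix a chart $U_{0}$. For some $T$, the space $N$ has a basis in $M_{U_{0}}\otimes W^{\dagger}_{T}(\Kp)[1/p]$. Choose a chart $U\subset U_{0}$ on which the elements of $T$ are regular. By proposition \ref{independence} we have $M_{U_{0}}\otimes\widetilde{Q}=M_{U}\otimes\widetilde{Q}$ for the field $\widetilde{Q}$ of this chart, so $N$ comes from a submodule of $M_{U}\otimes\widetilde{Q}$. Proposition \ref{localhull} gives the result over $U$. Finally, as $X$ is smooth, overconvergent subobjects of $E|_{U}$ extend uniquely to $X$ \cite[Proposition 5.3.1]{kedsemistable}.
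\end{proof}

As a check, this recovers the minimal slope theorem of \cite{tsuzuki,parabolicity} in dual form. Suppose that the fibres of two irreducible objects $E_{1}$ and $E_{2}$ have isomorphic parts of largest slope. The isomorphism is overconvergent by lemma \ref{isoclinic}. If $N$ is its graph, then $E_{N}\subset E_{1}\oplus E_{2}$ is the graph of an isomorphism.

\section{Full faithfulness}

We begin with two counterexamples, which explain our hypotheses. First, let $E$ be the Dieudonné isocrystal of a non-isotrivial elliptic curve, with $k$ finite. Then $\End(E)=\Qp$, whereas the fibre $E_{\Kp}$ is the sum of two lines of slopes $0$ and $1$. So some growth condition is needed.

Next, let $E$ be the Kummer isocrystal on $\mathbb{G}_{m}$, with basis $e_{0},e_{1}$ and:
\begin{equation*}
\varphi(e_{0})=p^{-1}e_{0}\text{,}\qquad\varphi(e_{1})=e_{1}\text{,}\qquad\nabla(e_{0})=0\text{,}\qquad\nabla(e_{1})=e_{0}\otimes\frac{dt}{t}\text{.}
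\end{equation*}
The vector $e_{1}$ is overconvergent and fixed by $\varphi$, but it is not horizontal. The next proposition shows that such extensions, of $\one$ by an object with negative slopes, are the only obstruction.

\begin{prop}\label{fixed}
Let $E$ be an overconvergent $F$-isocrystal on $X$, and let $E^{-}$ be its largest subobject whose generic slopes are all negative. Then the natural maps
\begin{equation*}
D_{\Kp}(E)^{\varphi=1}\longrightarrow D_{\Kp}(E/E^{-})^{\varphi=1}\longleftarrow\Hom(\one,E/E^{-})
\end{equation*}
are bijective.
\end{prop}

\begin{proof}
Both maps are injective, the first one because $D_{\Kp}(E^{-})^{\varphi=1}=0$. Put $E'\coloneqq E/E^{-}$, which has no nonzero subobject with only negative generic slopes. Let $v\in D_{\Kp}(E')$ be fixed by $\varphi$, and apply proposition \ref{hull} to the line $N\subset D_{\Kp}(E'\oplus\one)$ spanned by $(v,1)$. We get a subobject $E_{N}\subset E'\oplus\one$ with generic slopes at most $0$, whose part of slope $0$ is $N$. So $E_{N}\cap E'$ has only negative generic slopes, and must vanish. Hence $E_{N}$ is the graph of a morphism $\one\to E'$ inducing $v$.

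Conversely, a morphism $\one\to E'$ gives by pullback an extension $E''$ of $\one$ by $E^{-}$, with a map to $E$. By proposition \ref{reverse}, the submodule $D_{\Kp}(E'')^{\geqslant0}$ maps isomorphically to $D_{\Kp}(\one)$. This provides the required lift in $D_{\Kp}(E)^{\varphi=1}$.
\end{proof}

\begin{lemm}\label{splitting}
Let $0\to E'\to E''\to\one\to0$ be an exact sequence of convergent or overconvergent $F$-isocrystals on $X$. If $E''$ is semisimple and the generic slopes of $E'$ are negative, then the sequence splits.
\end{lemm}

\begin{proof}
It splits if we forget Frobenius, so it remains exact on horizontal sections. These form $\varphi$-modules over $W(k')[1/p]$, where the perfect field $k'$ is the algebraic closure of $k$ in $K$. The slopes of $H^{0}(X,E')$ are generic slopes of $E'$. So the part of slope $0$ of $H^{0}(X,E'')$ maps isomorphically to $H^{0}(X,\one)$, and $1$ lifts to a horizontal section fixed by $\varphi$.
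\end{proof}

Convergent and overconvergent isocrystals form Tannakian categories in characteristic zero, so semisimple objects are stable under duals and tensor products. We can now prove the main theorem.

\begin{thrm}\label{main}
Let $E_{1}$ and $E_{2}$ be semisimple overconvergent $F$-isocrystals on $X$. For a morphism of $\varphi$-modules $f\colon(E_{1})_{\Kp}\to(E_{2})_{\Kp}$, the following are equivalent:
\begin{enumerate}
\item $f$ comes from a morphism $E_{1}\to E_{2}$;
\item $f$ maps $D_{\Kp}(E_{1})$ to $D_{\Kp}(E_{2})$;
\item the matrix of $f$ in bases of $D_{\Kp}(E_{1})$ and $D_{\Kp}(E_{2})$ is subexponential.
\end{enumerate}
In particular, $D_{\Kp}$ is fully faithful on semisimple objects.
\end{thrm}

\begin{proof}
View $f$ as a fixed vector in the fibre of the semisimple object $E\coloneqq E_{1}^{\vee}\otimes E_{2}$. Clearly (1) implies (2), which is equivalent to (3) by proposition \ref{growth}. By lemma \ref{splitting}, the map $\Hom(\one,E)\to\Hom(\one,E/E^{-})$ is surjective. So proposition \ref{fixed} shows that (2) implies (1).
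\end{proof}

A convergent $F$-isocrystal $E$ on $X$ has a pullback $E^{\perf}$ to $X^{\perf}$. It is a module over $W(\mathcal{O}_{X^{\perf}})[1/p]$ with a Frobenius and no connection, given on a chart by $M\otimes W(A^{\perf})[1/p]$.

\begin{thrm}\label{convergent}
Let $E_{1}$ and $E_{2}$ be semisimple convergent $F$-isocrystals on $X$. Then $\Hom(E_{1},E_{2})=\Hom_{\varphi}(E_{1}^{\perf},E_{2}^{\perf})$.
\end{thrm}

\begin{proof}
Put $E\coloneqq E_{1}^{\vee}\otimes E_{2}$. Both sides embed in the fibre $E_{\Kp}$. Let $v$ be a global section of $E^{\perf}$ fixed by $\varphi$. On each chart, apply the convergent case of proposition \ref{localhull} to $E\oplus\one$ and the line spanned by $(v,1)$. By property (2), the resulting subobjects agree on overlaps. They glue to a subobject $E''\subset E\oplus\one$, which is semisimple. By property (1), it is an extension of $\one$ by an object with negative generic slopes, so lemma \ref{splitting} gives a section $\one\to E''$. The fibre of this section has slope $0$ and last coordinate $1$, so it equals $(v,1)$. Hence $v$ comes from a morphism $\one\to E$.
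\end{proof}

Suppose now that $k$ is finite. The Dieudonné isocrystal $E_{\mathcal{A}}$ of an abelian scheme $\mathcal{A}$ over $X$ is overconvergent \cite{etesse} and pure, hence semisimple \cite[\S4.3]{abecaro}. We write $D_{L}(\mathcal{A})\coloneqq D_{L}(E_{\mathcal{A}})$, which only depends on the generic fibre. By de Jong's isogeny theorem \cite[Theorem 2.6]{dejong} and the full faithfulness of the Dieudonné functor on $X$ \cite{dejongdieudonne}, we have:
\begin{equation}\label{isogeny}
\Hom(\mathcal{A}_{1},\mathcal{A}_{2})\otimes\Qp=\Hom(E_{\mathcal{A}_{2}},E_{\mathcal{A}_{1}})\text{.}
\end{equation}

\begin{coro}\label{tate}
Let $\mathcal{A}_{1}$ and $\mathcal{A}_{2}$ be abelian varieties over a finitely generated extension $K$ of $\mathbb{F}_{p}$. Then:
\begin{equation*}
\Hom(\mathcal{A}_{1},\mathcal{A}_{2})\otimes\Qp=\Hom_{\varphi}\left(D_{\Kp}(\mathcal{A}_{2}),D_{\Kp}(\mathcal{A}_{1})\right)\text{.}
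\end{equation*}
If they extend to abelian schemes over a smooth proper model $X$ of $K$, then:
\begin{equation*}
\Hom(\mathcal{A}_{1},\mathcal{A}_{2})\otimes\Zp=\Hom_{X^{\perf}}(\mathcal{A}_{1}[p^{\infty}],\mathcal{A}_{2}[p^{\infty}])\text{.}
\end{equation*}
\end{coro}

\begin{proof}
The first equality follows from \eqref{isogeny} and theorem \ref{main}, after spreading out. If $X$ is proper, convergent and overconvergent isocrystals coincide, so theorem \ref{convergent} applies. A homomorphism $f$ of $p$-divisible groups over $X^{\perf}$ is determined by its effect on Dieudonné modules at $\Kp$. Hence $p^{n}f$ comes from some $g\in\Hom(\mathcal{A}_{1},\mathcal{A}_{2})\otimes\Zp$, for some $n$. Then $g$ kills $\mathcal{A}_{1}[p^{n}]$, so it is divisible by $p^{n}$.
\end{proof}

\section{Monodromy}

For a $\varphi$-module $D$, let $\omega(D)$ be the $\Qp^{\mathrm{ur}}$-span of the vectors $v\in D\otimes B(\Kb)$ which satisfy an equation $\varphi^{b}(v)=p^{a}v$ with $b\geqslant1$. By the Dieudonné-Manin theorem, $\omega$ is a fibre functor, graded by the slopes \cite[\S3.1]{parabolicity}.

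Let $E$ be any overconvergent $F$-isocrystal on $X$, and put $V\coloneqq\omega(E_{\Kb})=\bigoplus_{\lambda}V_{\lambda}$. Let $G$ and $H_{L}$ be the Tannakian groups of $E$ and $D_{L}(E)$ for this fibre functor. These are algebraic groups over $\Qp^{\mathrm{ur}}$, and:
\begin{equation*}
H_{\Kb}\subset H_{\Kp}\subset G\subset\mathrm{GL}(V)\text{.}
\end{equation*}
Let $b$ be a common denominator of the slopes. The grading defines a cocharacter $\nu$ of $H_{\Kb}$ with weight $b\lambda$ on $V_{\lambda}$, whose image is the \textbf{slope torus} $S$.

Let $P\subset G$ be the stabilizer of the filtration by the $\bigoplus_{\mu\geqslant\lambda}V_{\mu}$, and let $P_{u}\subset P$ be the subgroup acting trivially on the graded pieces. Equivalently, $g\in P$ when $\nu(z)g\nu(z)^{-1}$ has a limit as $z\to0$, and $g\in P_{u}$ when this limit is $1$. So in any representation of $G$, the space of largest weight for $\nu$ is stable under $P$ and fixed pointwise by $P_{u}$. If $G$ is reductive, $P$ is parabolic with unipotent radical $P_{u}$.

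\begin{thrm}\label{monodromy}
We have $H_{\Kp}=P$ and $H_{\Kb}=S\ltimes P_{u}$.
\end{thrm}

\begin{proof}
By proposition \ref{reverse}, both groups lie in $P$. The graded module of $D_{\Kb}(E)$ is a sum of isoclinic modules, and so are its tensor constructions. By lemma \ref{isoclinic}, their parts of slope $0$ are trivial $\varphi$-modules. So $H_{\Kb}$ fixes all $S$-invariant tensors of the graded space of $V$. As $S$ is a torus, $H_{\Kb}$ acts on that space through $S$. Thus $S\subset H_{\Kb}\subset S\ltimes P_{u}$.

By Chevalley's theorem, $H_{L}$ is the stabilizer in $G$ of a line $\ell$ in a representation $V'$. We use extension of scalars for Tannakian categories \cite[\S4]{deligne}. It provides a finite unramified extension $\mathbb{Q}_{q}$ of $\Qp$, an object $E'$ with a $\mathbb{Q}_{q}$-action in the category generated by $E$, and a $\mathbb{Q}_{q}$-stable submodule $N\subset D_{L}(E')$, with the following property. The spaces $V'$ and $\ell$ are the eigenspaces of $\omega(E'_{\Kb})$ and $\omega(N)$ on which $\mathbb{Q}_{q}$ acts through its inclusion in $\Qp^{\mathrm{ur}}$. Frobenius permutes transitively the eigenspaces of $\mathbb{Q}_{q}$ and preserves the slopes. Since $\ell$ is a line, $N$ is isoclinic.

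Suppose $L=\Kp$. The subobject $E'_{N}$ of proposition \ref{hull} is stable under $\mathbb{Q}_{q}$ by minimality. It defines a subrepresentation of $V'$ whose space of largest weight is $\ell$. So $P$ stabilizes $\ell$, and $P\subset H_{\Kp}$.

Suppose $L=\Kb$. The sum of the conjugates of $N$ under $\Gal(\Kb/\Kp)$ is isoclinic and Galois stable. Its reduced echelon basis, with respect to a basis of $D_{\Kp}(E')$, is Galois invariant. So this sum comes from an isoclinic submodule of $D_{\Kp}(E')$. By proposition \ref{hull}, its image under $\omega$ is the space of largest weight of a representation of $G$, on which $P_{u}$ acts trivially. So $P_{u}$ fixes $\ell$, and $P_{u}\subset H_{\Kb}$.
\end{proof}

The following table compares the Tannakian groups of the fibre of $E$ with and without the growth condition. The last column follows from the middle one by passing to graded modules and using lemma \ref{isoclinic}. It was already known from \cite{parabolicity} and the Dieudonné-Manin theorem.
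\begin{equation*}
\begin{array}{|c|c|c|}
\hline L&\text{over }B^{\dagger}(L)&\text{over }B(L)\\
\hline\Kp&P&P/P_{u}\\
\hline\Kb&S\ltimes P_{u}&S\\
\hline
\end{array}
\end{equation*}

The group $S\ltimes P_{u}$ is solvable, but it is often large enough to rigidify $V$.

\begin{prop}\label{rigid}
Suppose that $E$ has at least two distinct generic slopes, and that the derived group of the identity component $G^{\circ}$ is absolutely almost simple and acts absolutely irreducibly on $V$. Then $\End_{\varphi}(D_{\Kb}(E))=\Qp$.
\end{prop}

\begin{proof}
By theorem \ref{monodromy}, we must show that the invariants of $S\ltimes P_{u}$ in $\End(V)$ are the scalars. We may extend scalars to $\overline{\mathbb{Q}}_{p}$. The group $G^{\circ}$ is reductive, its centre acts by scalars, and $\nu$ is not central. Consider a nontrivial irreducible summand of $\End(V)$ under $G^{\circ}$. The weights of $\nu$ on it are not all zero and their sum is zero, so the largest one is positive. By highest weight theory, the invariants of $P_{u}$ are exactly the space of largest weight, so $S\ltimes P_{u}$ has no nonzero invariant there. We conclude with Schur's lemma.
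\end{proof}

We end with the Torelli theorem announced in the introduction.

\begin{thrm}\label{torelli}
Let $E_{1}$ and $E_{2}$ be semisimple overconvergent $F$-isocrystals on $X$ whose fibres at $\Kp$ have isomorphic determinants. Suppose $\End_{\varphi}(D_{\Kb}(E_{1}))=\Qp$. Then $D_{\Kb}(E_{1})\cong D_{\Kb}(E_{2})$ if and only if $E_{1}$ and $E_{2}$ become isomorphic after a dominant étale pullback.
\end{thrm}

\begin{proof}
One direction follows from proposition \ref{independence}. Conversely, let $f$ be an isomorphism $D_{\Kb}(E_{1})\to D_{\Kb}(E_{2})$. All morphisms lie in $\Qp f$, so $\Gal(\Kb/\Kp)$ acts on $f$ through a continuous character $\chi$ with values in $\Qp^{\times}$. The determinant of $f$ is a $\Qp$-multiple of the given isomorphism of determinants, so it is Galois invariant. Hence $\chi$ has finite order, and $f$ is defined over $B^{\dagger}(K'^{\perf})$ for a finite Galois extension $K'$ of $K$.

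Let $X'$ be a finite étale Galois cover of a dense open of $X$, with function field $K'$. The pullbacks of $E_{1}$ and $E_{2}$ to $X'$ are semisimple, by \cite[Proposition 5.3.1]{kedsemistable} and because their socles are Galois stable. We conclude with theorem \ref{main} on $X'$.
\end{proof}

\begin{coro}
Let $K$ be a finitely generated extension of $\mathbb{F}_{p}$, and let $\mathcal{A}_{1}$ and $\mathcal{A}_{2}$ be abelian varieties over $\Kb$. Suppose that $\mathcal{A}_{1}$ is an elliptic curve with transcendental $j$-invariant, or that it is not supersingular and the monodromy group $G$ of a model contains $\mathrm{Sp}_{2g}$, where $g=\dim\mathcal{A}_{1}$. Then $\mathcal{A}_{1}$ and $\mathcal{A}_{2}$ are isogenous if and only if the $\varphi$-modules $D_{\Kb}(\mathcal{A}_{1})$ and $D_{\Kb}(\mathcal{A}_{2})$ are isomorphic.
\end{coro}

\begin{proof}
We may assume that both are defined over $K$. Let us check that $\End_{\varphi}(D_{\Kb}(\mathcal{A}_{1}))=\Qp$. In the second case a polarization gives $G\subset\mathrm{GSp}_{2g}$, and proposition \ref{rigid} applies. In the first case this algebra is contained in the algebra $\Qp\times\Qp$ spanned by the two slope projectors, which are Galois invariant. By corollary \ref{tate} it is therefore $\End(\mathcal{A}_{1})\otimes\Qp=\Qp$.

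The determinant of the Dieudonné isocrystal of an abelian variety of dimension $g$ is the Tate twist $\one(-g)$. So the result follows from theorem \ref{torelli} and \eqref{isogeny}, since the invertible elements of $\Hom(\mathcal{A}_{1},\mathcal{A}_{2})\otimes\Qp$ form an open set, in which the rational ones are dense.
\end{proof}

\end{document}
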